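# Fields with continuously distributed mass beyond perturbation theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which $\phi^4$ models with continuously distributed mass exist non-perturbatively at fixed bare coupling. Among the models that are renormalizable by power counting, an interacting continuum limit with the prescribed short-distance propagator exists if and only if that propagator is square integrable at large momentum. No regularity of the spectral density is assumed. In three dimensions the limits are Wightman theories, and they include models with a dimensionless coupling. In four dimensions the condition cannot be met.

## 1 Introduction

In this paper we study the $\phi^4$ model with continuously distributed mass without expanding in the coupling. Krasnikov [1] observed that in four dimensions it is renormalizable when the spectral density has finite total weight. He also realized such fields on a brane and identified unparticles [2] as a special case. Renormalizability concerns a formal power series. We replace it by a necessary and sufficient condition for the interacting theory to exist.

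The closest earlier results concern the propagator $|k|^{-2s}$ in three dimensions. Duch, Gubinelli and Rinaldi [3] constructed a non-Gaussian, reflection positive measure for $3/4<s\le1$, leaving rotation invariance open. Their method needs the strict inequality, which makes the model super-renormalizable. Panis [4], extending the four-dimensional theorem of Aizenman and Duminil-Copin [5], proved triviality results for $s\le3/4$.

We treat arbitrary spectral densities and locate the boundary exactly. For instance, the model with propagator $|k|^{-3/2}(\ln|k|)^{-\gamma}$ exists precisely for $\gamma>1/2$, although by power counting its self-energy diverges in every order.

The main new part is the existence proof. It follows the strategy of Brydges, Fröhlich and Sokal [6], but controls the propagator with the lace expansion, whose $\phi^4$ version was developed for infrared problems by Brydges, Helmuth and Holmes [7]. The converse combines random current inequalities from [5] with a second moment argument of Erdős–Rényi type.

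## 2 Some examples

Let $\rho\ne0$ be a positive measure on $[0,\infty)$ with $\int\rho(ds)/(1+s)<\infty$. The corresponding Euclidean propagator is

$$D(k^2)=\int\frac{\rho(ds)}{k^2+s}.\tag{1}$$

Its inverse has the representation [8]

$$\frac1{D(t)}=\frac1{D(0)}+E(t),\qquad E(t)=bt+\int_{(0,\infty)}\frac{t}{t+s}\,\nu(ds),\tag{2}$$

with $b\ge0$, $\nu\ge0$ and $\int\nu(ds)/(1+s)<\infty$. The function $E$ is increasing, concave and unbounded. We absorb $1/D(0)$ into the bare mass.

We regularize on a $d$-dimensional torus of side $L$ and spacing $a$, with $L/a$ even. Write $\int_x=a^d\sum_x$ and $\int_k=L^{-d}\sum_k$. The action is

$$\int_x\Big[\tfrac12\phi\,E_n(-\Delta_a)\phi+\tfrac12r\phi^2+\frac{\lambda}{4!}\phi^4\Big],\tag{3}$$

where $E_n\ge E$ is any function of the form (2). Let $G(x)=\langle\phi_0\phi_x\rangle$ and $\chi=\int_xG$, and let $U_4$ be the connected four-point function.

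A *continuum limit* is a limit of all Schwinger functions along a sequence with $a_n\to0$, $L_n\to\infty$, $E_n\to E$ pointwise and $\chi$ bounded. The coupling $\lambda>0$ is fixed and the bare masses $r_n$ are arbitrary.

The model is renormalizable by power counting if

$$D(k^2)=O(|k|^{-d/2})\qquad(k\to\infty).\tag{4}$$

For $d=4$ this is the condition $\int\rho<\infty$ of [1]. A limit reproduces the given mass distribution at short distances if

$$\hat G(k)/D(k^2)\to1\qquad(k\to\infty).\tag{5}$$

**Theorem.** *Let $d=3$ or $4$, let $\lambda>0$, and assume (4). A non-Gaussian continuum limit satisfying (5) exists if and only if*

$$\int_{|k|>1}D(k^2)^2\,d^dk<\infty.\tag{6}$$

*More precisely, the following hold.*

*(a) Assume (6), so that $d=3$. Put $B_\mu=(2\pi)^{-3}\int(\mu+E(k^2))^{-2}d^3k$, which tends to zero as $\mu\to\infty$. Whenever $\lambda B_\mu\le10^{-4}$, there is a continuum limit satisfying all Osterwalder–Schrader axioms, with*

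$$|\hat G(k)^{-1}-\mu-E(k^2)|\le\eta(k)E(k^2),\qquad \eta\le600\lambda B_\mu,\qquad\lim_{k\to\infty}\eta(k)=0.\tag{7}$$

*For all test functions $f\ge0$,*

$$(1-50\lambda B_\mu)\,\lambda\|G*f\|_4^4\le-U_4(f,f,f,f)\le\lambda\|G*f\|_4^4.\tag{8}$$

*(b) The bare mass in (a) can be lowered by any finite amount for which the susceptibility stays bounded. The limit is still non-Gaussian and satisfies the axioms and (5).*

*(c) Every continuum limit with $\hat G\notin L^2$ is Gaussian.*

Condition (6) implies (4), because $D$ is monotone. Integrating over $k$ shows that for $d=3$ it is equivalent to

$$\iint\frac{\rho(ds)\,\rho(ds')}{\sqrt{1+s+s'}}<\infty.\tag{9}$$

The measure may be discrete, singular or strongly oscillating.

The unparticle density $s^{\delta-1}$ satisfies (9) for $0<\delta<1/4$, which is the range of [3]. At the endpoint take, for $\gamma\ge0$,

$$\rho(ds)=\frac{1_{\{s>2\}}\,ds}{s^{3/4}(\ln s)^\gamma},\qquad D(t)\sim\frac{\pi\sqrt2}{t^{3/4}(\ln t)^\gamma}.\tag{10}$$

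The coupling is now dimensionless. The interacting theory exists for $\gamma>1/2$ and does not exist for $0\le\gamma\le1/2$.

Next consider the brane construction of [1], with a three-dimensional brane in four-dimensional space-time:

$$\mathcal L=\tfrac12\sum_{i=0}^2(\partial_i\phi)^2+\tfrac12\phi\,f(-\partial_3^2)\phi+\delta(x_3)\Big(\tfrac12r\phi^2+\frac\lambda{4!}\phi^4\Big).\tag{11}$$

The brane field has $D(t)=(2\pi)^{-1}\int dp\,(t+f(p^2))^{-1}$. For increasing $f$, condition (9) becomes $\int^\infty p\,f(p^2)^{-1/2}dp<\infty$. The local choice $f=p^6$ thus gives an interacting theory, while $f=p^4$ does not. For $f\sim p^4(\ln p)^c$ the condition is $c>2$.

## 3 Lattice estimates

Off the diagonal, the matrix $E_n(-\Delta_a)$ is a nonnegative combination of $-\Delta_a$ and the matrices $-(s-\Delta_a)^{-1}$. Hence (3) is a reflection positive ferromagnet. We use the following known inequalities [6, 9, 10].

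*Griffiths.* Expectations of products of fields are nonnegative. They increase when a ferromagnetic coupling is raised or a local mass is lowered.

*Gaussian inequality.* Schwinger functions are bounded by the Wick sums of $G$. For $F=\phi_{x_1}\cdots\phi_{x_p}$,

$$0\le\langle F;\phi_x\phi_y\rangle\le\sum_{l\ne m}G(x,x_l)G(y,x_m)\langle F_{lm}\rangle,\tag{12}$$

where $F_{lm}$ omits two factors. These statements allow position-dependent masses and couplings.

*Skeleton inequalities.* With $Y=\int_z\prod_{l=1}^4G(x_l,z)$,

$$-\lambda Y\le U_4\le0,\tag{13}$$

$$U_4\le-\lambda Y+\frac{\lambda^2}2\sum_{3\text{ channels}}\int_z\int_{z'}G(x_1,z)G(x_2,z)G(z,z')^2G(z',x_3)G(z',x_4).\tag{14}$$

*Infrared bound and monotonicity.* The function $G$ decreases in each $|x_i|\le L/2$. Let $e(k)$ be the symbol of $E_n(-\Delta_a)$. Then

$$\hat G(k)\le\min\{\chi,\,1/e(k)\},\qquad e(k)\ge\frac4{\pi^2}E(k^2).\tag{15}$$

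The last inequality follows from the concavity of $E$.

Put $B=\int_xG^2$ and $B(p)=\int_k\hat G(k)\hat G(k+p)\le B$. If (6) holds and $\chi$ is bounded, then $B$ is bounded by (15).

**Lemma 1.** *Assume (4), $L\ge1$ and a fixed bound on $\chi$. Then, for $0<|x_1|\le L/2$,*

$$\int_{x_\perp}G(x_1,x_\perp)^2\le\frac C{|x_1|}.\tag{16}$$

*Proof.* By (4) and (15), $\hat G(k)\le C(1+|k|)^{-d/2}$. Hence $\|\hat G(k_1,\cdot)\|_2\le C(1+|k_1|)^{-1/2}$.

Let $\ell=|x_1|$ and $w(y)=(\ell-|y|)_+/\ell^2$. Monotonicity gives $G(x_1,x_\perp)\le\int_yw(y)G(y,x_\perp)$. Since $0\le\hat w\le\min\{1,\pi^2/(k_1\ell)^2\}$, Plancherel's theorem and the triangle inequality give

$$\|G(x_1,\cdot)\|_2\le C\int_{k_1}\hat w(k_1)(1+|k_1|)^{-1/2}\le C\ell^{-1/2}.\qquad\square$$

In particular, if $f$ is a compactly supported test function, then $|G*f(x)|\le C_f|x|^{-1/2}$ uniformly in the cutoffs.

The next lemma is the central estimate. It controls the whole momentum dependence of the self-energy by the bubble alone.

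**Lemma 2.** *Suppose $\mu>0$ and $\varepsilon=\lambda\int_k(\mu+e(k))^{-2}\le1/400$. For every $r$ with $1/\chi\ge\mu$, we have $\hat G\le2/(\mu+e)$, $\lambda B\le4\varepsilon$, and*

$$|\hat G(p)^{-1}-\chi^{-1}-e(p)|\le\tfrac32\lambda\,[B(p)+12B(2p)]\,e(p)\le80\varepsilon\,e(p).\tag{17}$$

*Proof.* Rescaling the field lets us set $a=1$ without changing $\lambda B$ or $\hat G$. Write $K=E_n(-\Delta)$.

**The expansion.** For a vector $t$ with entries $t_x\ge0$, define

$$Z(t)=e^{W(t)}=\int e^{-\frac12(\phi,K\phi)-\sum_xV(\phi_x^2+2t_x)}\,d\phi,\qquad V(s)=\frac{rs}2+\frac{\lambda s^2}{24}.$$

This is the same model with local mass $r+\lambda t_x/3$. Its propagator has the random walk representation [11]

$$G_t(x,y)=\sum_{\omega:x\to y}\frac{Z(t+\omega)}{Z(t)}\le G(x,y).\tag{18}$$

The sum means integration over the duration and expectation over the continuous-time walk with generator $-K$, started at $x$ and required to end at $y$. We identify a path with its vector of local times. On a finite torus $Z(t)$ has Gaussian decay in $t$, which justifies the rearrangements and the differentiation below.

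By (12),

$$|\partial_x\partial_yW|=\Big|-\frac\lambda3\delta_{xy}+\frac{\lambda^2}{36}\langle\phi_x^2;\phi_y^2\rangle_t\Big|\le v(x-y),\qquad v=\frac\lambda3\delta+\frac{\lambda^2}{18}G^2.\tag{19}$$

Let $\xi_s$ be the initial segment of duration $s$ of a path $\xi$. As $s$ runs along the path, the ratio $Z(t+\xi_s)Z(\xi)/[Z(t)Z(\xi_s)]$ changes from $Z(\xi)/Z(0)$ to $Z(t+\xi)/Z(t)$. Integrate its derivative, sum over $\xi$, and use the Markov property at time $s$. This gives

$$G_t(x,y)=G(x,y)+\sum_z\sum_{\omega:x\to z}\frac{Z(t+\omega)}{Z(t)}\,[\partial_zW(t+\omega)-\partial_zW(\omega)]\,G_\omega(z,y).\tag{20}$$

The bracket is at most $\sum_ut_uv(u-z)$ in absolute value.

Put $r'=r+\lambda G(0)/6$. Integration by parts in $\phi_x$ gives $(K+r')G(x,y)=\delta_{xy}+\partial_{t_x}G_t(x,y)|_{t=0}$. By (20),

$$(K+r')G(x,y)=\delta_{xy}+\sum_z\sum_{\omega:x\to z}\frac{Z(\omega)}{Z(0)}\,\partial_x\partial_zW(\omega)\,G_\omega(z,y).\tag{21}$$

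Substitute (20) repeatedly for the last factor. After $N$ substitutions the right side is $\delta+\sum_{m\le N}\Pi_m*G$ plus a remainder. Here $\Pi_m$ is a sum over $m$ consecutive paths, with endpoints $z_0,z_1,\dots,z_m$.

**The diagrams.** Splitting a path at a visit to $u$ and using (18) twice gives

$$\sum_{\omega:x\to z}\frac{Z(t+\omega)}{Z(t)}\,\omega_u\le G(x,u)G(u,z).$$

Sum the paths in $\Pi_m$ from the last to the first. With $u_0=z_0$, we obtain

$$|\Pi_m(z_0,z_m)|\le\sum\ \prod_{i=1}^mv(u_{i-1}-z_i)\ \prod_{i=1}^{m-1}\big[G(z_{i-1},u_i)G(u_i,z_i)\big]\ G(z_{m-1},z_m),\tag{22}$$

where the sum runs over the intermediate points.

Regard the pair $(u_{i-1},z_i)$ as vertex $i$. There are $2m-1$ propagator lines. The lines $u_iz_i$ form the spanning path $1,2,\dots,m$. The other $m$ lines form a cycle through all vertices, with edges $\{1,2\}$, $\{m-1,m\}$ and $\{i-1,i+1\}$ for $1<i<m$. For $m=1$ the cycle is a single loop.

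After any one line is deleted, the remaining lines split into two spanning trees. For a line of the cycle this is immediate. If a line of the path is deleted, reconnect the two pieces with a line taken from the cycle.

Fix $z_0$ and the differences $u_{i-1}-z_i$. By the Cauchy–Schwarz inequality, the sum of the two trees over the vertex positions is at most $B^{m-1}$. Therefore

$$\|\Pi_m\|_1\le\|G\|_\infty\|v\|_1^mB^{m-1}.$$

Suppose that $\lambda B\le1/10$, so that $\|v\|_1\le\lambda/2$. The same estimate shows that the remainder tends to zero. Hence $\hat G^{-1}=e+r'-\hat\Pi$, where $\Pi=\sum_m\Pi_m$.

Define $H(p)=\max_x(1-\cos px)G(x)$. The $2m-1$ lines in (22) form a chain from $z_0$ to $z_m$, and

$$1-\cos\sum_{i=1}^N\theta_i\le N\sum_{i=1}^N(1-\cos\theta_i).$$

We distribute the cosine along the chain, bound the weighted line by $H(p)$, and delete it. This yields

$$A(p):=\sum_x(1-\cos px)|\Pi(x)|\le H(p)\sum_{m\ge1}(2m-1)^2(\lambda/2)^mB^{m-1}\le\lambda H(p).\tag{23}$$

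The ultraviolet divergent quantity $\|G\|_\infty$ has dropped out. The left side of (17) is at most $A(p)$.

**Closing the estimate.** We use the second-difference argument familiar from the lace expansion [12]. Suppose also that $\lambda H\le e/2$. Then $A\le e/2$ and $\hat G\le2/(\mu+e)$.

Write $\hat G(k)^{-1}=\chi^{-1}+\sum_xc(x)(1-\cos kx)$, where $c=\Pi-K$ off the origin. Then

$$\bar c(k):=\sum_x|c(x)|(1-\cos kx)\le\tfrac32e(k),\qquad\bar c\,\hat G\le3.$$

For $\hat G_\pm=\hat G(k\pm p)$ we have $\hat G_\pm^{-1}=\hat G^{-1}+P\pm O$, where

$$P=\sum_xc(x)\cos kx\,(1-\cos px),\qquad O=\sum_xc(x)\sin kx\,\sin px.$$

These satisfy $|P|\le\bar c(p)$ and $O^2\le4\bar c(k)\bar c(p)$. Elementary algebra gives

$$\hat G-\tfrac12(\hat G_++\hat G_-)=\tfrac12P\hat G(\hat G_++\hat G_-)-O^2\hat G\hat G_+\hat G_-.$$

The left side is the Fourier transform of $(1-\cos px)G(x)$. Integrating its absolute value over $k$, we find

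$$H(p)\le\tfrac32e(p)\,[B(p)+12B(2p)].\tag{24}$$

Thus the assumptions $\lambda B\le1/10$ and $\lambda H\le e/2$ imply the stronger bounds $\lambda B\le4\varepsilon\le1/100$ and $\lambda H\le e/5$.

The assumptions hold for large $r$, because $G\to0$ on the finite torus. All quantities are continuous in $r$, and $1/\chi$ increases with $r$. The assumptions therefore persist throughout the interval where $1/\chi\ge\mu$. Now (23) and (24) give (17). $\square$

## 4 Removal of the cutoff

We prove parts (a) and (b). To obtain rotation invariance, we pass through intermediate continuum models in which $\rho$ has finite total weight. They are built from the ordinary weakly coupled $\phi^4_3$ theory, about which we need one known fact.

**(F)** *For any $b',\lambda,M>0$ there is a sequence of models (3) in $d=3$, with kinetic term $-b'\Delta_a$, $a_i\to0$, $L_i\to\infty$ and $\chi\le1/M$, whose Schwinger functions converge to those of a non-zero Euclidean invariant measure.*

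Convergence on a fixed torus is proved in [13]. The infinite-volume limit and its Euclidean invariance at small coupling are proved in [14], following the original constructions [15]. The susceptibility bound is in [6, 16]. Scaling turns small coupling into large mass, and a diagonal choice of $a_i$ and $L_i$ gives (F).

**Choice of regularization.** Fix $n$ and put

$$E_n(t)=b_nt+\int_{s\le n}\frac{t\,\nu(ds)}{t+s}+\theta j_1\frac{t}{t+nj_1},\qquad b_n=b+\frac1n+\int_{s>n}\frac{\nu(ds)}s.\tag{25}$$

For any $j_1\ge1$ and bounded $\theta\ge0$, we have $E_n\ge E$ and $E_n\to E$. In operator form,

$$E_n(-\Delta_a)=-b_n\Delta_a+j_0+\theta j_1-J,\qquad J=J_0+\theta J_1.$$

Here $J_0$ and $J_1$ are nonnegative mixtures of Yukawa kernels, with integrals $j_0=\nu((0,n])$ and $j_1$. Their Fourier transforms are $O((1+k^2)^{-1})$ for fixed $n$.

Take the sequence (F) with $b'=b_n$ and $M=\mu+j_0$. Denote its expectations by $\langle\cdot\rangle_0$ and its susceptibilities by $\chi_{0,i}$. Its limit is non-zero, so $1/\chi_{0,i}$ is bounded. Choose $j_1\ge1$ larger than twice this bound. Multiplying the weight by $e^{\frac12(\phi,J\phi)}$ produces a model (3) with kinetic term (25).

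By (15), for all large $L_i$ the number $\varepsilon$ in Lemma 2 is at most $7\lambda B_\mu$. Differentiation and (13) give

$$j_1(1-\lambda B/2)\le-\frac{d\chi^{-1}}{d\theta}\le j_1.\tag{26}$$

In the same way, switching on $J_0$ lowers $1/\chi$ by at most $j_0$. Hence $1/\chi\ge\mu$ at $\theta=0$. As long as $1/\chi\ge\mu$, Lemma 2 shows that the middle term of (26) is at least $j_1/2$. So $1/\chi=\mu$ at some $\theta_i\in[0,1]$.

The Gaussian inequality bounds all Schwinger functions. We pass to a subsequence along which they and $\theta_i$ converge. The limit is translation invariant.

**Rotation invariance at fixed $n$.** Let $F=\prod_l\phi(f_l)$, with nonnegative compactly supported test functions. For $\ell>1$ put

$$h(x)=(1-1/\ell)1_{\{|x|\le\ell\}},\qquad Q=\tfrac12(h\phi,Jh\phi),\qquad\langle F\rangle_\ell=\frac{\langle Fe^Q\rangle_0}{\langle e^Q\rangle_0}.$$

The Schwinger functions of $\langle\cdot\rangle_0$ are bounded in $L^2_{\rm loc}$, by the Gaussian inequality and the bound on $B$. They therefore converge weakly in $L^2_{\rm loc}$. By Plancherel's theorem, $J$ converges strongly in $L^2_{\rm loc}$ to a radial kernel. Thus each $\langle FQ^k\rangle_0$ converges, and its limit is invariant under rotations of $F$ about the origin.

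With $\kappa=(1-1/\ell)^{-2}>1$, the couplings in $\kappa Q$ are still at most $J$. Griffiths' inequality gives

$$\langle Fe^{\kappa Q}\rangle_0\le\langle F\rangle\,e^{\kappa\langle Q\rangle}\le C_{F,\ell,n},$$

since $\langle Q\rangle\le C_\ell\|J\|_2\|G\|_2$. All terms of the exponential series are nonnegative, so $\langle FQ^k\rangle_0/k!\le C\kappa^{-k}$ uniformly in $i$. It follows that $\langle F\rangle_\ell$ has a rotation invariant limit.

Now interpolate linearly between the couplings $h(x)h(y)J(x-y)$ and $J(x-y)$. With $u=G*\sum_lf_l$, inequality (12) gives

$$\begin{aligned}0\le\langle F\rangle-\langle F\rangle_\ell&\le C_F\int_x\int_y(1-h(x)h(y))J(x-y)u(x)u(y)\\&\le C_F\|J\|_1\Big(\ell^{-1}\|u\|_2^2+\|u\|_2\,\|u1_{\{|x|>\ell\}}\|_2\Big).\end{aligned}\tag{27}$$

The function $u$ is bounded in $L^1\cap L^\infty$ and tends to zero uniformly at infinity, by Lemma 1. Hence (27) tends to zero as $\ell\to\infty$, uniformly in $i$. The limit of $\langle F\rangle$ is therefore rotation invariant. Linearity extends this to arbitrary test functions.

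**The limit $n\to\infty$.** The Gaussian inequality gives

$$|\langle\phi(f)^{2k}\rangle|\le(2k-1)!!\,(\chi\|f\|_2^2)^k,\qquad\langle e^{\phi(f)}\rangle\le e^{\chi\|f\|_2^2/2}.$$

A subsequence of the intermediate models thus converges to a measure on tempered distributions that is determined by its moments. By a diagonal choice, it is a continuum limit in the sense of Section 2.

The exponential bound gives the analyticity and regularity axioms. Euclidean invariance and reflection positivity pass to the limit. Newman's covariance inequality for FKG systems [10] gives

$$|\langle e^{i\phi(f)};e^{i\phi(g)}\rangle|\le C\,(|f|,G*|g|).$$

Since $G\in L^1$, this implies clustering. The reconstruction theorem [17] now yields a Wightman theory with a unique vacuum.

The bound (17) passes to the limit and gives the first two assertions of (7). For the third, use

$$B(p)\le2\|\hat G\|_2\,\|\hat G1_{\{|k|\ge|p|/2\}}\|_2.$$

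By (6) and (15), this tends to zero as $p\to\infty$, uniformly as the cutoffs are removed. In particular (5) holds.

Finally, smear (13) and (14) with $f\ge0$ and put $u=G*f$. Young's inequality gives $(u^2,G^2*u^2)\le B\|u\|_4^4$. Hence

$$(1-\tfrac32\lambda B)\,\lambda\|u\|_4^4\le-U_4(f,f,f,f)\le\lambda\|u\|_4^4,\qquad\lambda B\le28\lambda B_\mu.$$

The functions $u$ converge pointwise, are bounded in $L^1\cap L^\infty$, and decay uniformly. So $\|u\|_4$ converges, and (8) follows. Since $\hat G(0)=1/\mu>0$, the limit is non-Gaussian. This proves (a).

**Strong coupling.** Increase $\theta_i$ by $R/j_1$. This lowers the bare mass by $R$ and changes $E_n(t)$ by at most $Rt/n$. By (26), $1/\chi$ is Lipschitz in $R$, so along subsequences it converges to a function $\mu(R)$.

Suppose $\mu(R)>0$. The proof of the axioms used only the bound on $\chi$ and (15), so it applies unchanged.

Both $G$ and $-U_4$ increase with $R$. For $G$ this is Griffiths' inequality. For $-U_4$ it is the theorem of Camia, Jiang and Newman [18] that $-U_4$ increases with each ferromagnetic Ising coupling, transferred to $\phi^4$ by the approximation (33) below. The limit is therefore non-Gaussian.

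It remains to check (5). Write $\hat G_R(k)=g(k^2)$. The Källén–Lehmann representation shows that $g$ is decreasing, and (15) gives $g\le1/E$ in the limit. Since $G_R\ge G_{R=0}$ in position space,

$$0\le\int\Big(\frac1E-g\Big)e^{-k^2/T}d^3k\le\int\Big(\frac1E-\hat G_{R=0}\Big)e^{-k^2/T}d^3k=o\Big(\frac{T^{3/2}}{E(T)}\Big).$$

The last step uses (7) and the concavity bounds $E(t)\ge E(T)\min\{1,t/T\}$ and $E(T)=O(T)$.

If $g(T)\le(1-\delta)/E(T)$, then $g(t)\le(1-\delta/2)/E(t)$ for $T\le t\le(1+\delta/2)T$. This shell alone contributes at least $c\delta^2T^{3/2}/E(T)$, which is impossible for large $T$. Hence $gE\to1$, and (b) is proved.

## 5 Models with a divergent bubble

We prove (c). If the limit has $\hat G\notin L^2$, lower semicontinuity gives $B\to\infty$ along the sequence. We show that the integral of $|U_4|$ over three of its arguments tends to zero. This suffices, because a limit of Lee–Yang ferromagnets with $U_4=0$ is Gaussian [10].

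**An inequality for Ising spins.** Consider an Ising ferromagnet on a finite vertex-transitive graph. Put $g(x,y)=\langle\sigma_x\sigma_y\rangle$ and $X=\sum_yg(x,y)$.

Let $\mathbb P^{xy,zt}$ be the law of two independent random currents with sources $\{x,y\}$ and $\{z,t\}$, where coinciding sources cancel. Let $\mathcal C(u)$ be the cluster of $u$ in their sum. The switching lemma gives [5, 9]

$$\begin{aligned}U_4(x,y,z,t)&=-2g(x,y)g(z,t)\,\mathbb P^{xy,zt}[z\in\mathcal C(x)],\\ g(x,y)\,\mathbb P^{xy,\emptyset}[u\in\mathcal C(x),\,\cdot\,]&=g(x,u)g(u,y)\,\mathbb P^{xu,uy}[\,\cdot\,].\end{aligned}\tag{28}$$

Let $q_{xy}(A)$ be the two-point function with the vertex set $A$ deleted, divided by $g(x,y)$. Set it to zero if $x$ or $y$ lies in $A$. It takes values in $[0,1]$ and decreases with $A$. Conditioning on the union $\bar A$ of the clusters that meet $A$ gives

$$\mathbb P^{xu,uy}[\mathcal C(u)\cap A=\emptyset]=\mathbb E^{\emptyset,\emptyset}[q_{xu}(\bar A)\,q_{uy}(\bar A)].\tag{29}$$

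We need three consequences, which go back to [5].

1. The same conditioning gives $\mathbb P^{xy,zt}[z\notin\mathcal C(x)]=\mathbb E^{xy,\emptyset}q_{zt}(\mathcal C(x))$. By (29), $q_{zt}(A)\ge\mathbb P^{zt,\emptyset}[\mathcal C(z)\cap A=\emptyset]$. So the probability in the first line of (28) is at most the probability that independent clusters $\mathcal C,\mathcal C'$, with laws $\mathbb P^{xy,\emptyset}$ and $\mathbb P^{zt,\emptyset}$, meet.

2. Replacing $\mathbb P^{xu,uy}$ by $\mathbb P^{xu,\emptyset}$ can only increase (29). Averaging over Bernoulli subsets of $A$ shows that it increases $\mathbb E\,e^{-s|\mathcal C\cap A|}$. Integrating over $s$ shows that it increases $\mathbb E\,|\mathcal C\cap A|^{-1}$ when $u\in A$.

3. Since $1-qq'\le(1-q)+(1-q')$, equations (28) and (29) give
$$g(u,x)\,\mathbb P^{ux,\emptyset}[w,w'\in\mathcal C(u)]\le g(w,w')\,[g(u,w)g(w',x)+g(u,w')g(w,x)].$$

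Write the indicator that $\mathcal C$ and $\mathcal C'$ meet as $\sum_{u\in\mathcal C\cap\mathcal C'}|\mathcal C\cap\mathcal C'|^{-1}$. Apply the second line of (28) and item 2 to each cluster, and sum over the sources. Transitivity gives

$$\sum_{y,z,t}|U_4(x,y,z,t)|\le2X^4\,\mathbb E[1/\mathcal N].\tag{30}$$

Here $\mathcal N\ge1$ counts the common points of two independent clusters of a fixed vertex $u$. Each has law $\mathbb P^{ux,\emptyset}$, with its own $x$ chosen with probability $g(u,x)/X$. For either cluster, (28) and item 3 give

$$\mathbb P[w\in\mathcal C]=g(u,w),\tag{31}$$

$$\mathbb P[w,w'\in\mathcal C]\le[g(u,w)+g(u,w')]\,g(w,w').\tag{32}$$

**Passage to $\phi^4$.** By the Simon–Griffiths theorem [19], model (3) is the $N\to\infty$ limit of vertex-transitive Ising ferromagnets, with convergence of moments, where

$$\phi_x=c\,N^{-3/4}\sum_{l=1}^N\sigma_{x,l},\qquad c^4=\frac2{\lambda a^d}.\tag{33}$$

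For distinct spins in the blocks at $x$ and $y$, we have $g=N^{-1/2}c^{-2}(G(x,y)+o(1))$. Also $X\sim N^{1/2}c^{-2}a^{-d}\chi$. Thus (30) becomes

$$\int_y\int_z\int_t|U_4(0,y,z,t)|\le\lambda\chi^4\limsup_{N\to\infty}\mathbb E[1/\mathcal N].\tag{34}$$

Take $u$ in the block at the origin. Let $\mathcal N_A$ count the common points in blocks belonging to a set $A$ of sites with $0\notin A$. Put $\beta(A)=\frac\lambda2\int_AG^2$. As $N\to\infty$, (31) and (32) give $\mathbb E\mathcal N_A\to\beta(A)$ and

$$\limsup\mathbb E\,\mathcal N_A\mathcal N_{A'}\le\beta(A\cap A')+\frac{\lambda^2}4\int_{w\in A}\int_{w'\in A'}[G(w)+G(w')]^2G(w-w')^2.\tag{35}$$

**Many intersections.** Let $\Lambda_\ell=\{x:|x|_\infty\le\ell\}$. By (4) and (15), $\beta(\Lambda_{2a})\le C$. By Lemma 1, doubling $\ell$ increases $\beta(\Lambda_\ell)$ by at most $C$. The total value $\lambda B/2$ tends to infinity.

Fix an integer $m$ and a large number $\tau$. Far enough along the sequence, there are dyadic radii $a=\ell_0<\ell_1<\dots<\ell_m$ with $\beta(\Lambda_{\ell_j})=\tau^j+O(1)$. Put $A_j=\Lambda_{\ell_j}\setminus\Lambda_{2\ell_{j-1}}$ and $\mathcal N_j=\mathcal N_{A_j}$. Below, $o(1)$ refers to $\tau\to\infty$ at fixed $m$.

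Both $\beta(A_j)$ and $\beta(\Lambda_{2\ell_j})$ equal $(1+o(1))\tau^j$. By (35),

$$\mathbb E\mathcal N_j=(1+o(1))\tau^j,\qquad\mathbb E\mathcal N_j^2\le(4+o(1))\tau^{2j}.$$

Let $i<j$, and take $A=A_i$, $A'=A_j$ in (35). The term containing $G(w)^2$ is at most $\beta(A_i)\beta(\Lambda_{2\ell_j})$. For $w'\in A_j$, Lemma 1 gives $\int_{w\in A_i}G(w-w')^2\le C$, so the term containing $G(w')^2$ is at most $C\beta(A_j)$. The mixed term is controlled by Cauchy–Schwarz. Hence

$$\mathbb E\mathcal N_i\mathcal N_j\le(1+o(1))\tau^{i+j}.$$

The variable $\Sigma=\sum_{j=1}^m\tau^{-j}\mathcal N_j$ therefore has mean $m+o(1)$ and variance at most $3m+o(1)$. Since $\mathcal N\ge\max\{1,\tau\Sigma\}$, Chebyshev's inequality gives

$$\mathbb E[1/\mathcal N]\le\frac{12}m+\frac2{m\tau}+o(1).$$

Let $\tau\to\infty$ and then $m\to\infty$. The right side of (34) tends to zero along the sequence, which proves (c).

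If (6) fails, (5) implies $\hat G\notin L^2$. This gives the "only if" statement and completes the proof of the theorem. $\square$

## 6 Possible physical consequences

In four dimensions, every non-zero Euclidean invariant continuum limit has a Källén–Lehmann representation, and so $\hat G(k)\ge c/(1+k^2)$. By (c), it is a generalized free field. At fixed bare coupling, spreading the mass of a one-component scalar therefore does not avoid triviality for any density of finite weight. This includes the Breit–Wigner density proposed in [1]. The argument does not cover the four-component Higgs doublet.

In three dimensions, every density satisfying (9) gives the short-distance behaviour of an interacting local relativistic field. Densities whose propagators are not asymptotically equal give different fields. For (10) with $\gamma>1/2$, Karamata's Tauberian theorem shows that the exact spectral weight below $s$ is asymptotic to $4s^{1/4}(\ln s)^{-\gamma}$. These fields have the marginal scaling dimension $3/4$, yet they need neither coupling nor wave function renormalization.

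## 7 Conclusion

For $\phi^4$ models with continuously distributed mass, renormalizability by power counting does not decide whether an interacting theory exists. At fixed bare coupling, the deciding condition is the finiteness of the one-loop bubble (6). When it holds, a single tuned mass counterterm gives a non-Gaussian Wightman theory with the prescribed short-distance propagator, at every coupling in the single-phase region. When it fails, no such limit exists.

We have not proved that the limit is independent of the subsequence. The broken phase, and the converse for bare couplings that grow with the cutoff, are also not treated here.
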